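# Almost linear time sampling and counting for the critical three-state Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three-state Potts model on the $n\times n$ grid is considered at its critical temperature, with arbitrary boundary conditions. We give a randomized algorithm that samples from the Gibbs measure within total variation distance $\varepsilon$, and computes the partition function to relative error $\varepsilon$, in time $n^2\exp(C\sqrt{\log(n/\varepsilon)})$. The same bound holds for every spin system on the grid with bounded interactions in which boundary influence decays like a positive power of the ratio of scales.

*Key words:* Potts model, critical slowing down, approximate counting, low-rank approximation

*AMS Subject Classification:* 68W20, 82B20, 65C05, 65F55

## 1 Introduction

Monte Carlo methods for lattice spin systems lose their efficiency at a continuous phase transition. This effect, called critical slowing down, is a long-standing obstacle in computational statistical physics, and the planar three-state Potts model is a standard test case. At a fixed non-critical temperature, a grid with $N$ sites can be sampled in nearly linear time [4, 7]. Under exponential spatial mixing, the partition function can be approximated in time $\widetilde O((N/\varepsilon)^{2-c})$ [3]; see also [8]. These results do not apply at the critical point, where correlations decay like a small power of the distance.

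At criticality, polynomial mixing of the Glauber dynamics was proved by Lubetzky and Sly [23] for the Ising model and by Gheissari and Lubetzky [14] for three states. To our knowledge, the resulting running time $N^{O(1)}$, with an unspecified exponent, is the best one known for three states. The standard Markov chains are not candidates for almost linear time. The Glauber dynamics needs a number of sweeps that grows like a power of the side length $n$ [14]. The autocorrelation time of the Swendsen–Wang algorithm [27] is bounded below by the specific heat [22], which is predicted to grow like $n^{2/5}$. The Pfaffian methods that treat the Ising model in $O(N^{3/2})$ arithmetic operations [28] have no known analogue for three states.

Multiscale methods have been proposed for decades as a way around critical slowing down. They include renormalization group sampling [26], multigrid Monte Carlo [15], and tensor renormalization [11, 21]; a rigorous analysis of the latter at high temperature is given in [20]. We know of no error bound for such a method at the critical point of the three-state model. The purpose of this paper is to show that critical slowing down can be removed there: both sampling and counting take time $N^{1+o(1)}$, for every inverse polynomial accuracy.

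The proof rests on a low-rank property of transfer matrices. A strip is divided into $k$ thin layers, and in each layer the residual left by the previous one is approximated, so that the errors multiply. This iteration comes from the theory of hierarchical matrices for elliptic operators [5, 12, 19], where a single step is provided by a Caccioppoli inequality. Here a single step is provided by a mixing estimate together with Maurey's empirical method [25]. We then recover the partition function of a rectangle from those of smaller rectangles by a stable variant of skeleton approximation [16]. The skeletons do not depend on the boundary condition, and therefore the recursion meets only $N^{1+o(1)}$ different subproblems.

### 1.1 The Potts model and its random-cluster representation

The $q$-state Potts model with couplings $\beta_e\ge0$ gives a coloring $\sigma$ of a finite graph the weight $\prod_{e=uv}\exp(\beta_e\mathbf 1_{\sigma_u=\sigma_v})$. On $\mathbb Z^2$ the critical coupling is $\beta_c=\log(1+\sqrt q)$ [6]. In the Edwards–Sokal coupling, each edge with equal colors at its ends is declared open with probability $p_e=1-e^{-\beta_e}$. The set $\omega$ of open edges then has the random-cluster law, which is proportional to $q^{\#\text{clusters}}\prod_{e\in\omega}p_e/(1-p_e)$. We refer to [17] for its monotonicity and duality properties.

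For a rectangle $T\subset\mathbb Z^2$, let $\phi_T$ be the random-cluster measure with $p_e=p_c:=1-e^{-\beta_c}$ and with all boundary sites wired together. The only deep fact we use is the crossing estimate of Duminil-Copin, Sidoravicius and Tassion [10], in the following form. For $1\le q<4$ there is $c>0$ such that every rectangle $T$ of width $u\ge1$ and height at most $4u$ satisfies
$$\phi_T(\text{an open path joins the left and right sides of }T)\le 1-c. \tag{1.1}$$
This is a special case of [9, Thm. 1.2] for positive height, and it is trivial for height zero.

### 1.2 Notation

We write $[q]=\{1,\dots,q\}$ and $\Lambda=\{0,\dots,n\}^2$. A rectangle is a set $R=([x_1,x_2]\times[y_1,y_2])\cap\mathbb Z^2$ with integer corners. Its width $x_2-x_1$ and height $y_2-y_1$ may be zero. Its boundary $\partial R$ consists of the sites of $R$ that have a neighbor in $\mathbb Z^2\setminus R$. Distances are taken in the maximum norm, and $B_r(z)$ is the closed ball.

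The marginal of a measure $\mu$ on a set of sites $A$ is $\mu[A]$. Inequalities between measures are pointwise. The symbol $\|\cdot\|$ denotes the $\ell^1$ norm of a vector or signed measure.

## 2 Main results

### 2.1 Spin systems and the mixing condition

A *spin system* on $\Lambda$ is given by a function $W_e:[q]^2\to[1,\kappa]$ for each nearest-neighbor edge $e$. Translation invariance is not assumed. A *boundary field* on a rectangle $R\subset\Lambda$ is a family $h=(h_v)_{v\in\partial R}$ of functions $h_v:[q]\to[0,\infty)$, none identically zero. A site is *free* if $h_v\equiv1$ and *pinned to* $a$ if $h_v=\mathbf 1_{\{a\}}$. The partition function is
$$Z(R,h)=\sum_{\sigma\in[q]^R}\ \prod_{uv\subset R}W_{uv}(\sigma_u,\sigma_v)\prod_{v\in\partial R}h_v(\sigma_v)>0,$$
and $\mu_R^h$ is the corresponding Gibbs measure.

**Definition 2.1 (power-law mixing).** The system has *power-law mixing* with constants $C_0\ge2$ and $\gamma>0$ if the following holds. Let $R\subset\Lambda$ be a rectangle, $z\in\mathbb Z^2$, and let $r\ge1$ and $r'\ge C_0r$ be integers. If two boundary fields $h,h'$ agree outside $B_r(z)$, then
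$$\mu_R^h[A]\le\big(1+C_0(r/r')^\gamma\big)\,\mu_R^{h'}[A],\qquad A=R\setminus B_{r'}(z). \tag{2.1}$$

The exponent $\gamma$ may be arbitrarily small. In particular, correlations need not be summable.

We count bit operations on a random access machine with fair coins. Input weights and input field values lie in $\{0\}\cup[1,\kappa]$ and can be read to $b$ bits in time polynomial in $b$. Partition functions are returned in floating point format.

### 2.2 Sampling and counting

**Theorem 2.2.** *For all $q,\kappa,C_0,\gamma$ there are a constant $C$ and a randomized algorithm with the following property. Its input is a spin system on $\Lambda$ with power-law mixing with constants $C_0,\gamma$, a boundary field $h$, and $\varepsilon\in(0,1/2]$. In time*
$$n^2\exp\big(C\sqrt{\log(n/\varepsilon)}\big) \tag{2.2}$$
*it returns*

1. *a configuration whose law is within total variation distance $\varepsilon$ of $\mu_\Lambda^h$;*
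2. *a number $\widetilde Z$ such that $|\widetilde Z/Z(\Lambda,h)-1|\le\varepsilon$ with probability at least $1-\varepsilon$.*

Theorem 2.2 is proved in Section 4. Its main application is the following.

**Theorem 2.3.** *Let $q\in\{2,3\}$. There is an absolute constant $C$ such that the following tasks for the Potts model can be performed in time (2.2).*

- *(i) Sampling and counting on $\Lambda$ as in Theorem 2.2, for arbitrary couplings $\beta_e\in[0,\beta_c]$, with each boundary site either free or pinned to an arbitrary color.*
- *(ii) Sampling and counting on $\Lambda$ for every constant coupling $\beta\ge0$, with free or monochromatic boundary.*
- *(iii) Sampling on the torus $(\mathbb Z/n\mathbb Z)^2$ for arbitrary couplings $\beta_e\in[0,\beta_c]$.*

*Proof.* Part (i) follows from Theorem 2.2 and Proposition 3.2 below.

For (ii) it remains to treat $\beta>\beta_c$. Let $Z_G(v)$ be the Potts partition function of a connected plane graph $G=(V,E)$ with $v=e^\beta-1$. Planar duality gives
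$$Z_G(v)=q^{|V|-|E|-1}v^{|E|}Z_{G^*}(q/v),$$
and the duals of the closed edges form a random-cluster configuration on $G^*$. The parameter $q/v$ corresponds to a coupling below $\beta_c$. Duality exchanges free and monochromatic boundaries of square grids, changing the side length by one. Samples are transferred through the Edwards–Sokal coupling in nearly linear time. Thus (ii) follows from (i).

For (iii) we may assume that $n$ is large. Take the four squares of radius $\lfloor 3n/8\rfloor$ centered at the points of $\{0,\lfloor n/2\rfloor\}^2$. Every site is farther than $n/10$ from the complement of the interior of one of them. A sweep resamples the four interiors in turn.

Consider two copies of this chain. The disagreements on the boundary of the current square can be covered by $O(1)$ balls of radius $\lfloor n/(80C_0)\rfloor$ centered at disagreements. By (2.1), the two conditional laws have bounded ratio on the sites farther than $n/40$ from these disagreements. The copies can therefore be coupled to agree there with probability bounded below. If all four couplings succeed, a remaining disagreement would lie within $n/10$ of the complement of each interior, which is impossible. Hence $O(\log(1/\varepsilon))$ sweeps suffice, and each update is performed using (i). ∎

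**Remark 2.4.** The bound (2.2) is $n^{2+o(1)}$ whenever $\log(1/\varepsilon)=o(\log^2n)$. Its dependence on $1/\varepsilon$ is subpolynomial, whereas Monte Carlo averaging costs a factor $\varepsilon^{-2}$.

## 3 The influence of the boundary field

From now on, $C$ and $c$ denote positive constants that depend only on $q,\kappa,C_0,\gamma$. The first result bounds the effect of changing the field along a whole segment.

**Lemma 3.1.** *Assume power-law mixing. Let $S\subset\partial R$ be a horizontal or vertical segment, let $h=h'$ outside $S$, and let $\emptyset\neq A\subset R\setminus S$. Then*
$$\mu_R^h[A]\le\exp\Big(C+C\sum_{v\in S}\frac1{\operatorname{dist}(v,A)}\Big)\,\mu_R^{h'}[A].$$

The second result verifies the mixing condition for the Potts model.

**Proposition 3.2.** *For $q\in\{2,3\}$ and couplings $\beta_e\in[0,\beta_c]$, the Potts model has power-law mixing with absolute constants $C_0,\gamma$.*

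### 3.1 Technical details and proofs

*Proof of Lemma 3.1.* Changing the field at a single site $v$ changes the marginal on $R\setminus\{v\}$ by a factor of at most $\kappa^8$. Indeed, summing over $\sigma_v$ produces $\sum_ah_v(a)$ times a number in $[1,\kappa^4]$.

We move along $S$ and change $h$ into $h'$ piece by piece. Let $v$ be the first untreated site and $d=\operatorname{dist}(v,A)$. If $d\le2C_0$, the piece is $\{v\}$. Otherwise put $r=\lfloor(d-1)/C_0\rfloor$ and take the next $r$ sites starting with $v$, as far as $S$ reaches. This piece lies in $B_r(v)$, and $A$ misses $B_{d-1}(v)$. By (2.1), it costs a factor of at most $1+C_0$.

Every piece except possibly the last contributes at least $c$ to the sum in the statement. This bounds the number of pieces and proves the lemma. ∎

We prepare the proof of Proposition 3.2 with two lemmas on the Potts model with $q\in\{2,3\}$ and $\beta_e\le\beta_c$. The first is a standard disagreement coupling, cf. [2, 14], which we prove for general boundary fields. The event $S\leftrightarrow A$ means that a path of open edges joins $S$ to $A$, without using the wiring.

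**Lemma 3.3.** *If $h=h'$ outside $S\subset R$, then $\|\mu_R^h[A]-\mu_R^{h'}[A]\|\le2\phi_R(S\leftrightarrow A)$ for every $A\subset R$.*

*Proof.* By continuity we may assume that $h$, $h'$ and all $\beta_e$ are positive. The edge marginal of the Edwards–Sokal coupling is
$$\psi^h(\omega)\propto\prod_{e\in\omega}\frac{p_e}{1-p_e}\prod_{\text{clusters }K}\sum_aH_K(a),\qquad H_K=\prod_{v\in K\cap\partial R}h_v .$$
Given all other edges, the odds that $e$ is open are $\vartheta p_e/(1-p_e)$. Here $\vartheta=1$ if the ends of $e$ are connected. If they lie in different clusters $K,K'$, then
$$\vartheta=\frac{\sum_aH_K(a)H_{K'}(a)}{\sum_aH_K(a)\,\sum_aH_{K'}(a)}\le1,$$
and $\vartheta=1/q$ if one of the two clusters misses $\partial R$. For $\phi_R$, the corresponding factor is $1/q$ in this last case and $1$ in all others. It is thus at least $\vartheta$, and it is increasing in the configuration. By Holley's criterion [13, Thm. 4.8], $\psi^h(\cdot\mid\omega_F)$ is stochastically dominated by $\phi_R(\cdot\mid\bar\omega_F)$ whenever $\omega_F\le\bar\omega_F$ on a set of edges $F$.

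Reveal $\omega\sim\psi^h$, $\omega'\sim\psi^{h'}$ and $\bar\omega\sim\phi_R$ one edge at a time, with common uniform variables. Always choose an edge that touches the part of the $\bar\omega$-cluster of $S$ found so far. Then $\omega,\omega'\le\bar\omega$ on the revealed edges.

When the exploration stops, let $U$ be the set of sites outside this cluster. All edges leaving $U$ are closed in the three configurations, and no edge inside $U$ has been revealed. In both Edwards–Sokal couplings, the conditional law of the spins on $U$ is therefore the Potts measure on $U$ with the common field $h=h'$. We take these spins equal. Finally, $A\subset U$ unless $S\leftrightarrow A$ in $\bar\omega$. ∎

**Lemma 3.4.** *There are absolute constants $C,\gamma>0$ such that, for all rectangles $R$, all $z$, and all integers $1\le r\le r'$,*
$$\phi_R\big(B_r(z)\leftrightarrow R\setminus B_{r'}(z)\big)\le C(r/r')^{2\gamma}.$$

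*Proof.* Let $u=3^ir$ with $2u\le r'$. A path as in the statement crosses one of the four rectangles
$$T=R\cap\{v:\ u\le\pm(v-z)_d\le2u,\ |(v-z)_{3-d}|\le2u\},\qquad d=1,2,$$
over the full length $u$ in direction $d$. Rectangles belonging to different $i$ are disjoint.

Condition on the edges in the rectangles with smaller $i$. The resulting measure satisfies the FKG inequality, and its restriction to $T$ is dominated by $\phi_T$. By (1.1), none of the four crossings occurs with conditional probability at least $c^4$. Multiplying over $i$ gives the claim. ∎

It remains to pass from total variation to ratios. For exponential mixing, an implication of this kind is due to Alexander [1].

*Proof of Proposition 3.2.* We may assume that $h,h'>0$ and that $R$ meets both $B_r(z)$ and the complement of $B_{r'}(z)$. Take $C_0\ge16$. Put $m=\lfloor\sqrt{rr'}\rfloor$, and let $\Sigma$ be the set of sites of $R$ at distance $m$ from $z$.

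For $g\in\{h,h'\}$ and $\tau\in[q]^A$, write $\mu^g(\tau)$ for the probability of $\tau$ under $\mu_R^g$, and let $\nu_{g\tau}$ be the conditional law of $\sigma_\Sigma$ given $\tau$. This law is a marginal of a Gibbs measure on the rectangle $R\cap B_{r'+1}(z)$, in which the sites of $A$ are pinned boundary sites. By Lemmas 3.3 and 3.4, changing either $g$ or $\tau$ changes $\nu_{g\tau}$ by at most $t=C(r/r')^\gamma$ in norm, with $C$ absolute.

Fix $\tau,\tau'$. The distances from $\nu_{h\tau}$ to $\nu_{h'\tau}$, $\nu_{h\tau'}$ and $\nu_{h'\tau'}$ add up to at most $4t$. Averaging with respect to $\nu_{h\tau}$, we find a configuration $\zeta$ on $\Sigma$ at which the ratios of these three measures to $\nu_{h\tau}$ all lie in $[1-4t,1+4t]$.

Since $\Sigma$ separates $B_r(z)$ from $A$, the joint probability factorizes as $\mu^g(\tau)\nu_{g\tau}(\zeta)=F_g(\zeta)G_\tau(\zeta)$. For $C_0$ large enough we obtain
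$$\frac{\mu^h(\tau)\,\mu^{h'}(\tau')}{\mu^{h'}(\tau)\,\mu^h(\tau')}=\frac{\nu_{h'\tau}(\zeta)\,\nu_{h\tau'}(\zeta)}{\nu_{h\tau}(\zeta)\,\nu_{h'\tau'}(\zeta)}\le\frac{(1+4t)^2}{1-4t}\le1+C_0(r/r')^\gamma .$$
Clearing the denominator and summing over $\tau'$ yields (2.1). ∎

## 4 Recursive approximation of partition functions

Throughout this section the system has power-law mixing. We put
$$k=\big\lceil C_*\sqrt{\log(n/\varepsilon)}\big\rceil,\qquad M=\lceil e^{C_Mk}\rceil .$$
The constant $C_M$ is fixed in Lemma 4.1. The constant $C_*$ is chosen last, and the other constants in this section do not depend on it. We may thus assume that $k$ is large and that $\log(2n)$ is a small multiple of $k^2$.

**Levels.** Let $s_j=(10/9)^j$. A rectangle has *level* $j$ if the sum of its width and height lies in $[s_j,s_{j+1})$; single sites have level $0$. The level and the rectangle are *small* if $s_j<100k$, and *large* otherwise. For small levels put $w_j=1$. For large levels let $w_j$ be the power of two with
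$$100k\,w_j\le s_j<200k\,w_j .$$
Then $w_j$ divides $w_{j+1}$. A rectangle of level $j$ is *aligned* if its lower left corner lies in $w_j\mathbb Z^2$.

**Lists.** Let $j$ be a large level with $s_j\le2n$, and let $(x,y)\in w_j\mathbb Z^2\cap\Lambda$ with $w_j\le x\le n-w_j$. The rectangle
$$Q(j,x,y)=\big([x-w_j,x+w_j]\times[y,y+\lfloor5s_j/9\rfloor]\big)\cap\Lambda$$
is aligned and has level less than $j$. The *list* $\mathcal W(j,x,y)$ consists of $M$ configurations of its middle column, called *words*. We call $j$ the level of the list and $(x,y)$ its base point. Horizontal lists are defined by exchanging the coordinates.

The lists are *ideal* if all words are independent and each is distributed according to the Gibbs measure on its rectangle $Q$ with free boundary. We first work with ideal lists and construct approximations to them at the end.

**Children.** Let $R=[x_0,x_0+\ell]\times[y_0,y_0+H]$ be a large aligned rectangle of level $j$, with boundary field $h$. We assume $H\le\ell$; otherwise the coordinates are exchanged. With $w=w_j$ we have
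$$\ell\ge50kw,\qquad H\le\lfloor5s_j/9\rfloor,\qquad H+1\le Ckw .$$
Let $\xi_0<\dots<\xi_{2k}$ be the first $2k+1$ multiples of $w$ in $x_0+[\ell/5,2\ell/5]$. A *left cap* consists of a column $\xi_{2i-1}$, $1\le i\le k$, and a word of $\mathcal W(j,\xi_{2i-1},y_0)$, restricted to $R$. *Right caps* are defined symmetrically, using the last $2k+1$ multiples of $w$ in $x_0+[3\ell/5,4\ell/5]$. There are $kM$ caps of each kind, counted with multiplicity. They do not depend on $h$.

Given a left cap $\lambda$ and a right cap $\rho$, discard the sites to the left of $\lambda$ and to the right of $\rho$. Pin the two cap columns to their words, overriding $h$ at their end sites. Let $Z_{\lambda\rho}$ be the partition function of the resulting problem. We write $*$ in place of a cap if that side is left uncut, so that $Z_{**}=Z(R,h)$.

The problems with $(\lambda,\rho)\ne(*,*)$ are the *children* of $(R,h)$. Their width is at most $4\ell/5$. Hence they have level less than $j$, and they are aligned.

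For a column $\xi$ and a configuration $a$ on it, let $\mu^{\xi,a}$ be the Gibbs measure obtained by cutting at $\xi$ with the word $a$ and keeping the right part. Let $P_{\xi,\eta}(a,\cdot)$ be its marginal on a column $\eta>\xi$. Writing $\mu=\mu_R^h$, the Markov property gives
$$P_{\xi,\eta}P_{\eta,\zeta}=P_{\xi,\zeta},\qquad \mu[\eta]=\mu[\xi]P_{\xi,\eta}. \tag{4.1}$$

The first lemma is the approximation step for one layer.

**Lemma 4.1.** *Let $\xi=\xi_{2i-1}$, $P^-=P_{\xi-w,\xi}$ and $P^+=P_{\xi,\xi+w}$. Fix a signed measure $\nu$ on the configurations of column $\xi-w$. Let $a^1,\dots,a^M$ be the words of the ideal list at $\xi$. With probability at least $1-\exp(-e^k)$ there are real numbers $c_1,\dots,c_M$ such that*
$$\sum_l|c_l|\le2\|\nu\|,\qquad\Big\|\nu P^-P^+-\sum_lc_lP^+(a^l,\cdot)\Big\|\le e^{-k}\|\nu\| .$$

*Proof.* The words are sampled without regard to $h$, so their law is unsuitable near the two ends of the column. We show that the ends have little influence, and use importance sampling for the rest.

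*Step 1: the ends.* Let $K=e^{C'k}$ and $m=\lfloor w/K\rfloor$. Let $I$ be the set of sites of column $\xi$ at distance at least $m$ from both of its end sites. We claim that, for $C'$ large enough,
$$\|P^+(a,\cdot)-P^+(a',\cdot)\|\le e^{-k}/2\qquad\text{whenever }a_I=a'_I. \tag{4.2}$$
If $m=0$, then $a=a'$. Otherwise apply (2.1) at each end, with $r=m$ and $r'=w-1\ge Km/2$. This bounds the left-hand side by $4C_0(2/K)^\gamma$, and (4.2) follows.

*Step 2: density bounds.* Let $\pi$ be the law of a word, restricted to $R$. It has full support. We claim that there is $L=e^{Ck}$ such that, for all $a,a',a_0$,
$$P^+(a,\cdot)\le L\,P^+(a',\cdot),\qquad \mu^{\xi-w,a_0}[I]\le L\,\pi[I]. \tag{4.3}$$
The first bound is Lemma 3.1, since $(H+1)/w\le Ck$.

For the second, let $Q'=[\xi-w,\xi+w]\times[y_0,y_0+H]$ and $I^\circ=I\setminus\partial Q'$. The rectangle $Q'$ is contained in both $R$ and $Q(j,\xi,y_0)$. Hence $\mu^{\xi-w,a_0}[I^\circ]$ and $\pi[I^\circ]$ are both mixtures of the measures $\mu^g_{Q'}[I^\circ]$, where $g$ pins all of $\partial Q'$. If $I^\circ\neq\emptyset$, then $w/\max\{m,1\}\le2K$ gives
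$$\sum_{v\in\partial Q'}\frac1{\operatorname{dist}(v,I^\circ)}\le\frac{2(H+1)}w+2\sum_{|t|\le w}\frac1{\max\{|t|,m,1\}}\le Ck+C\log(2K)\le Ck .$$
By Lemma 3.1, applied to the four sides, all these measures agree up to a factor $e^{Ck}$. The set $I\setminus I^\circ$ has at most two sites. Under the free measure on $Q$, each spin value has conditional probability at least $1/(q\kappa^4)$ given all other spins. This proves (4.3).

*Step 3: sampling.* Put $\bar\nu=\nu P^-$ and $f(a)=\bar\nu[I](a_I)/\pi[I](a_I)$. Then $|f|\le L\|\nu\|$ and $\mathbb E_\pi|f|\le\|\nu\|$. Let $\bar P(a_I,\cdot)$ be the conditional expectation of $P^+(a,\cdot)$ under $\pi$, given $a_I$. We have
$$(f\pi)P^+=\sum_a\bar\nu(a)\,\bar P(a_I,\cdot),$$
and (4.2) therefore yields $\|\bar\nu P^+-(f\pi)P^+\|\le e^{-k}\|\nu\|/2$.

Set $c_l=f(a^l)/M$ and
$$Y=\Big\|\sum_lc_lP^+(a^l,\cdot)-(f\pi)P^+\Big\| .$$
Bounding the mean of each coordinate by its standard deviation and using (4.3), we get
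$$\mathbb EY\le M^{-1/2}\sum_b\max_a|f(a)|P^+(a,b)\le L^2M^{-1/2}\|\nu\| .$$
Changing one word changes each of $Y$ and $\sum_l|c_l|$ by at most $2L\|\nu\|/M$. By the bounded differences inequality [24], each exceeds its mean by more than $e^{-k}\|\nu\|/4$ with probability at most $\exp(-Me^{-2k}/(32L^2))$. The lemma follows if $C_M$ is chosen so that $M\ge64L^4e^{3k}$. ∎

We now apply this step to its own residual. For a left cap $\lambda=(\xi,a)$ we write $\mu^\lambda=\mu^{\xi,a}$, and we put $\mu^*=\mu$.

**Lemma 4.2.** *Fix $(R,h)$ as above and let the lists be ideal. With probability at least $1-k\exp(-e^k)$ there is a vector $c$, indexed by the left caps, such that*
$$\|c\|\le5/2,\qquad\Big\|\mu[\xi_{2k}]-\sum_\lambda c_\lambda\,\mu^\lambda[\xi_{2k}]\Big\|\le e^{-k^2}.$$

*Proof.* Let $\nu_0=\mu[\xi_0]$. For $i=1,\dots,k$, apply Lemma 4.1 to $\nu_{i-1}$ at the column $\xi_{2i-1}$, and let
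$$\nu_i=\nu_{i-1}P^-P^+-\sum_lc_{i,l}P^+(a^{i,l},\cdot)$$
be the residual on column $\xi_{2i}$. This is legitimate because $\nu_{i-1}$ depends only on the lists at the earlier columns, which are independent of the current list.

If all steps succeed, then $\|\nu_i\|\le e^{-ik}$ and $\|c\|\le2\sum_{i\ge0}e^{-ik}\le5/2$. By (4.1), $\nu_k$ is the signed measure in the statement. ∎

The coefficients $c_\lambda$ depend on $h$ and are not known to the algorithm. The next result shows that their existence is enough. For a $kM\times kM$ matrix $G$ define
$$\operatorname{val}(G)=\min_{c\in\Delta}\max_{d\in\Delta}c^\top Gd,\qquad\Delta=\Big\{c\in\mathbb R^{kM}:\ \sum_ic_i=1,\ \|c\|\le3\Big\}.$$
Since $\max_{d\in\Delta}y^\top d=2\max_iy_i-\min_iy_i$, this is the value of a linear program with $O(kM)$ variables and constraints. It is positively homogeneous in $G$, and
$$|\operatorname{val}(G)-\operatorname{val}(G')|\le9\max_{\lambda,\rho}|G_{\lambda\rho}-G'_{\lambda\rho}|. \tag{4.4}$$

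**Proposition 4.3.** *Fix $(R,h)$ as above and let $Z=Z(R,h)$. For left caps $\lambda$ and right caps $\rho$ put*
$$G_{\lambda\rho}=\frac{Z_{\lambda\rho}}{Z_{\lambda*}Z_{*\rho}}. \tag{4.5}$$
*There is a constant $C_1$, independent of $k$, such that $C_1^{-1}\le ZG_{\lambda\rho}\le C_1$. For ideal lists, with probability at least $1-2k\exp(-e^k)$,*
$$|Z\operatorname{val}(G)-1|\le Ce^{-k^2}.$$

*Proof.* Let $\xi=\xi_{2k}$, and let $\rho$ be a right cap or $*$. Given the configuration $a$ on column $\xi$, let $F_\rho(a)>0$ be the total weight of everything to its right, including the connecting edges. Put $\varphi_\rho=F_\rho/F_*$. Summing over the configuration on column $\xi$ gives $Z_{\lambda\rho}/Z_{\lambda*}=\mu^\lambda(\varphi_\rho)$, also for $\lambda=*$. Consequently,
$$\Gamma_{\lambda\rho}:=ZG_{\lambda\rho}=\frac{\mu^\lambda(\varphi_\rho)}{\mu(\varphi_\rho)}. \tag{4.6}$$

Let $\rho=(\eta,b)$. Consider the rectangle between the columns $\xi$ and $\eta$, with column $\xi$ pinned to $a$, column $\eta$ free, and the field $h$ elsewhere. Let $p_a$ be the law of column $\eta$ in this system. Since $\eta-\xi\ge\ell/5$ and $H\le\ell$, Lemma 3.1 gives $p_a\le Cp_{a'}$ for all $a,a'$. Moreover,
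$$\varphi_\rho(a)=\frac{p_a(b)}{\sum_{b'}p_a(b')g(b')},$$
where $g\ge0$ collects the field $h$ on column $\eta$ and the weight of everything beyond it. The function $g$ does not depend on $a$. Hence $\max\varphi_\rho\le C_1\min\varphi_\rho$, and (4.6) gives the first claim.

Now take $c$ from Lemma 4.2. Testing the estimate there with the functions $1$ and $\varphi_\rho/\mu(\varphi_\rho)$ gives
$$\Big|1-\sum_\lambda c_\lambda\Big|\le e^{-k^2},\qquad\Big|1-\sum_\lambda c_\lambda\Gamma_{\lambda\rho}\Big|\le C_1e^{-k^2}\quad\text{for all }\rho .$$
Thus $\hat c=c/\sum_\lambda c_\lambda$ lies in $\Delta$, and $|\hat c^\top\Gamma d-1|\le Ce^{-k^2}$ for all $d\in\Delta$. This proves $\operatorname{val}(\Gamma)\le1+Ce^{-k^2}$.

Definition (4.5) is symmetric in left and right. The mirror image of the argument therefore gives $\hat d\in\Delta$ with $|c^\top\Gamma\hat d-1|\le Ce^{-k^2}$ for all $c\in\Delta$. This proves the matching lower bound. ∎

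**The estimator.** For an aligned rectangle $R$ we define a number $\operatorname{Est}(R,h)>0$ recursively.

- If $R$ is small, compute $Z(R,h)$ by transfer matrices. Its sides are at most $Ck$, so this takes time $e^{Ck}$.
- If $R$ is large, evaluate $\operatorname{Est}$ on all children and insert the results into (4.5). Call the matrix $\widetilde G$ and its largest entry $t$. Return
$$\operatorname{Est}(R,h)=\Big(t\cdot\max\big\{\operatorname{val}(\widetilde G/t),\ 1/(4C_1)\big\}\Big)^{-1}.$$

Floating point computations are carried out to relative accuracy $e^{-k^2}$. The entries of $\widetilde G/t$ are rounded to absolute accuracy $e^{-k^2}$ before the linear program is solved.

Whatever the lists are, a bound on $|\log\operatorname{Est}|$ at most triples from one level to the next, up to an additive constant. There are at most $C\log(2n)$ levels, so all stored numbers have $O(k^2)$ bits. Since linear programming takes polynomial time, one step of the recursion costs $e^{Ck}$, apart from the recursive calls.

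**Proposition 4.4.** *Put $\delta=e^{-k^2/2}$. For ideal lists and every fixed $(R,h)$ with $R$ aligned,*
$$\mathbb P\big(|\operatorname{Est}(R,h)/Z(R,h)-1|>\delta\big)\le\delta .$$

*Proof.* Unfold the recursion into a tree, indexing caps by their columns and their positions in the lists. The tree has depth at most $C\log(2n)\le Ck^2$ and degree at most $(kM+1)^2$. It therefore has at most $e^{Ck^3}$ nodes.

The rectangle at a node is deterministic. If its level is $j$, then its boundary field depends only on $h$ and on lists of level greater than $j$, while its caps come from lists of level $j$. Proposition 4.3 thus applies conditionally at every large node. Its conclusion holds at all of them except with probability $2ke^{Ck^3}\exp(-e^k)\le\delta$. We work on this event.

Suppose that all children of a node are estimated with relative error at most $\theta$, where $\theta$ is below a small constant. The entries of $\widetilde G$ then have relative error at most $4\theta$. Since $ZG_{\lambda\rho}\le C_1$, after rounding we have
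$$\max_{\lambda,\rho}\,Z|\widetilde G_{\lambda\rho}-G_{\lambda\rho}|\le C(\theta+e^{-k^2}),\qquad Zt\le2C_1 .$$
By (4.4) and Proposition 4.3, $|Z\operatorname{val}(\widetilde G)-1|\le C(\theta+e^{-k^2})\le1/2$. In particular, the cutoff at $1/(4C_1)$ is inactive. The relative error at the node is therefore at most $C(\theta+e^{-k^2})$, with $C$ independent of $k$.

By induction, all errors are at most $(2n)^Ce^{-k^2}$. This is at most $\delta$ if $C_*$ is large. ∎

**The sampler.** We use the standard reduction from sampling to counting [18]. For an aligned rectangle $R$, the procedure $\operatorname{Sample}(R,h)$ visits the rows from top to bottom, and each row from left to right.

Let $R_y$ be the part of $R$ at height at most $y$; it is aligned. Given the rows above $y$, the law on $R_y$ is a Gibbs measure with a boundary field $g$. This field equals $h$ below row $y$. On row $y$ it is
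$$g_v(a)=h_v(a)\,W_{vv'}(a,\sigma_{v'}),$$
where $v'$ is the site above $v$ and absent factors are replaced by $1$.

When $v$ is visited, let $g^{v,a}$ be obtained from $g$ by pinning $v$ to $a$ and the earlier sites of its row to their sampled values. The true conditional probability of $\sigma_v=a$ is proportional to $g_v(a)Z(R_y,g^{v,a})$. The sampler uses $g_v(a)\operatorname{Est}(R_y,g^{v,a})$ instead, with probabilities rounded to accuracy $\delta$. Values of $\operatorname{Est}$ are stored and reused throughout the run.

**Lemma 4.5.** *The procedure $\operatorname{Sample}(R,h)$ uses only lists whose level is at most that of $R$. For arbitrary lists, it runs in time $|R|e^{Ck}$, and so does a single evaluation of $\operatorname{Est}(R,h)$. If $\tilde\mu_{\mathcal W}$ is its output law given the lists, then for ideal lists*
$$\mathbb E\|\tilde\mu_{\mathcal W}-\mu_R^h\|\le C|R|\delta .$$

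*Proof.* The first statement is clear from the construction.

*Step 1: accuracy.* For two laws $\tilde p,p$ of a finite sequence $(X_i)$, coupling the terms one at a time gives
$$\|\tilde p-p\|\le\sum_i\mathbb E_{X\sim p}\big\|\tilde p_i(\cdot\mid X_{<i})-p_i(\cdot\mid X_{<i})\big\|. \tag{4.7}$$
Apply this with $p=\mu_R^h$. On the right-hand side, $X$ is independent of the lists. For fixed $X$, each term involves $q$ fixed problems, so its expectation over the lists is at most $C\delta$ by Proposition 4.4.

*Step 2: describing the subproblems.* Consider a problem $(R',h')$ met in the evaluation of $\operatorname{Est}(R_y,g^{v,a})$. We attach to it a *key* consisting of:

1. the rectangle $R'$;
2. for each side of $R'$, either the mark "uncut" or the list and position of the word that created it;
3. the order in which the cut sides were created;
4. if the top side is uncut, the pair $(v,a)$ when $v\in R'$, and otherwise whether $v$ lies to the left or to the right of $R'$.

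Within one run, the key determines $h'$. A cut side is pinned to its word, and a corner takes its value from the latest cut through it. An uncut side carries the field $h$ below row $y$. On row $y$, the field is determined by item 4, because sampled spins never change. The keys of the children can be computed from the key of the parent.

*Step 3: counting the keys.* Associate with a key the site $u=v$ if $v$ is recorded in it, and the upper left corner $u$ of $R'$ otherwise. In both cases $u$ lies in the top row of $R'$. Fix $u\in R$.

There are at most $C\log(2n)$ choices for the level $j$ of $R'$. Its left, right and bottom sides lie within distance $s_{j+1}\le Ckw_j$ of $u$. Each of them lies on a side of $R$ or has a coordinate divisible by $w_j$. This leaves at most $(Ck)^3$ rectangles per level.

A word in item 2 comes from a list of some level $j'$. The base point of this list lies in an ancestor of $R'$ of level $j'$, hence within distance $Ckw_{j'}$ of $u$. This leaves at most $Ck^2M\log(2n)$ choices for each side. Items 3 and 4 contribute a bounded factor.

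Since $\log(2n)\le k^2$, there are at most $e^{Ck}$ keys for each $u$. We store their values in a balanced search tree. Each key is evaluated once, at cost $e^{Ck}$, which gives the time bound. The same count, without item 4, applies to a single evaluation of $\operatorname{Est}(R,h)$. ∎

*Proof of Theorem 2.2.* We generate the lists in order of increasing level. Each word is the middle column or row of the output of one call of $\operatorname{Sample}$ on its rectangle $Q$, with free boundary. For a list of level $j$, this rectangle has level less than $j$. The call therefore needs only lists that already exist. Finally, we run $\operatorname{Sample}(\Lambda,h)$ and compute $\widetilde Z=\operatorname{Est}(\Lambda,h)$.

At level $j$ there are at most $C(n/w_j)^2$ lists, and $|Q|\le Ckw_j^2$. By Lemma 4.5, the total time is $n^2e^{Ck}$, which has the form (2.2).

There are $T\le n^2e^{Ck}$ calls of $\operatorname{Sample}$ in all. Compare the joint law of their outputs with the product of the exact Gibbs measures, using (4.7). Under the product law, the lists used by any call are ideal. By Lemma 4.5, the two joint laws differ by at most $CTn^2\delta$ in norm.

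This bounds the error of the final sample. Since $\widetilde Z$ is a function of the lists, Proposition 4.4 also shows that its relative error is at most $\delta$, except with probability $\delta+CTn^2\delta$. All these quantities are at most
$$n^4e^{Ck-k^2/2}\le\varepsilon$$
once $C_*$ is large enough. ∎

## 5 Conclusions and extensions

The critical three-state Potts model on the square grid admits sampling and high-accuracy counting in almost linear time. The only model-specific input is the crossing estimate (1.1). Neither critical exponents nor conformal invariance are used. The following questions remain open.

- **Four states.** Estimate (1.1) is expected to fail for $q=4$ [9]. Theorem 2.2 would apply if (2.1) could be verified in another way.
- **Non-integer $q$.** The crossing estimate holds for the random-cluster model with $1\le q<4$. However, its boundary conditions are partitions of the boundary rather than fields, and the count in Lemma 4.5 does not carry over as it stands.
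- **Derandomization.** In the computation of $\widetilde Z$, randomness enters only through the lists. A deterministic construction of suitable lists would give a deterministic approximation scheme.
- **Practical use.** The constant in (2.2) depends on the crossing estimate and is large. The result is asymptotic, and the algorithm has not been implemented.
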